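\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\cE}{\mathcal E}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Global asymptotic stability of the degree-one vortex\\
for the Ginzburg--Landau heat flow in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be the degree-one vortex of the Ginzburg--Landau equation in $\R^2$.
We prove that the heat flow starting from $V+w_0$ converges to $V$ in $H^1$
for every $w_0\in H^1(\R^2)$, with no smallness or symmetry assumption.
After a finite time the solution has exactly one zero,
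and we find the logarithmic law by which this zero returns to the origin.
\end{abstract}

\section{Introduction}

Vortices of the Ginzburg--Landau heat flow have received much attention since the formal analysis of Neu~\cite{Neu}.
Their motion is well understood in the limit of vanishing core size; see e.g.\ \cite{BOS,JS,Lin,LX}.
Less is known about the large time behavior of a fixed solution in the plane when the degree at infinity is not zero.
The energy is then infinite and the linearized operator has no spectral gap.

We consider complex-valued solutions to the Cauchy problem
\begin{equation}\tag{P}
\left\{
\begin{array}{ll}
\partial_tu=\Delta u+(1-|u|^2)u & \quad\mbox{in}\quad\R^2\times(0,\infty),\vspace{3pt}\\
u(\cdot,0)=V+w_0 & \quad\mbox{in}\quad\R^2,
\end{array}
\right.
\end{equation}
where $w_0\in H^1:=H^1(\R^2;{\bf C})$. Here $V=f(r)e^{i\theta}$ in polar coordinates, and $f$ is the positive solution to
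\begin{equation}\label{ode}
f''+\frac{f'}{r}-\frac{f}{r^2}+(1-f^2)f=0,\qquad f(0)=0,\qquad f(\infty)=1.
\end{equation}

Weinstein and Xin~\cite{WX} proved that $V$ is asymptotically stable, with algebraic rates,
under small perturbations that share its rotational symmetry (see also \cite{Gu}).
For general perturbations they showed that the linearized flow is a contraction in $L^2$
and that zero is a resonance.
The minimality and nondegeneracy of $V$ were established in \cite{Mi,DFK}.
Gravejat, Pacherie and Smets~\cite{GPS} obtained a nonlinear coercivity estimate
and deduced orbital stability for the Gross--Pitaevskii flow.
For recent work on other evolution problems near a vortex, see \cite{LPPSS,PP}.
In degree zero, Bauman, Chen, Phillips and Sternberg~\cite{BCPS} proved that vortices annihilate in finite time.
As far as we know, the nonlinear asymptotic stability of $V$ for problem~(P) without symmetry has remained open,
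and no convergence result is available for large perturbations.
We settle the question for all $w_0\in H^1$.
\vspace{3pt}

Let us fix the notation.
We write $B(x,R)$ for open discs, $B_R:=B(0,R)$, $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, and
$(g,h):=\RE\int_{\R^2}g\bar h\,dx$.
The renormalized energy of $u\in V+H^1$ is
\begin{equation}\label{en}
\cE(u):=\lim_{R\to\infty}\int_{B_R}\big(e(u)-e(V)\big)\,dx,
\qquad e(u):=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2.
\end{equation}
Our first theorem says that $V$ is stable and attracts the whole space $V+H^1$.

\begin{theorem}\label{T1}
Let $w_0\in H^1$ and let $u$ be the solution to problem~{\rm (P)}.
\begin{itemize}
\item[{\rm (a)}] As $t\to\infty$,
$$
\|u(t)-V\|_{H^1}+\|u(t)-V\|_\infty\to0,\qquad \cE(u(t))=o(t^{-1}).
$$
\item[{\rm (b)}] There is $T>0$ such that $u(t)$ has exactly one zero $a(t)$ for $t\ge T$. For every $\gamma<1/2$,
$$
\|u(t)-V(\cdot-a(t))\|_\infty=O(t^{-\gamma})\quad\mbox{as}\quad t\to\infty.
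$$
\item[{\rm (c)}] There are absolute constants $\kappa_0,C>0$ such that
$\sup_{t\ge0}\|u(t)-V\|_{H^1}\le C\|w_0\|_{H^1}$ if $\|w_0\|_{H^1}\le\kappa_0$.
\end{itemize}
\end{theorem}

The second theorem describes the motion of the zero.

\begin{theorem}\label{T2}
For every $w_0\in H^1$ there is $b\in\R^2$ such that
\begin{equation}\label{law}
\frac\pi2\,a(t)\log t=b-\int_{B_{\sqrt t}}\RE(\overline{w_0}\,\nabla V)\,dx+o(1)\quad\mbox{as}\quad t\to\infty.
\end{equation}
Moreover, $|b|\le C\|w_0\|_{H^1}^2$ if $\|w_0\|_{H^1}\le\kappa_0$.
\end{theorem}

Together they give the rate of convergence.

\begin{corollary}\label{C1}
For every $w_0\in H^1$ we have $\|u(t)-V\|_\infty=o((\log t)^{-1/2})$ as $t\to\infty$.
If in addition $(1+|x|)^{-1}w_0\in L^1(\R^2)$, then
$$
\lim_{t\to\infty}\big\|(\log t)(u(t)-V)+a_*\cdot\nabla V\big\|_\infty=0,
\qquad a_*:=\frac2\pi\big(b-(w_0,\nabla V)\big).
$$
\end{corollary}

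\begin{remark}
{\rm (i)} The datum $V+w_0$ may contain any number of additional vortex pairs. All of them disappear in finite time.
The limit is $V$ itself, which is consistent with the symmetries of the equation
because $e^{i\vartheta}V(\cdot-x_0)-V\notin L^2$ unless $e^{i\vartheta}=1$ and $x_0=0$.
The case of degree $-1$ follows by conjugation.
\vspace{3pt}\newline
{\rm (ii)} The rates are sharp.
Let $w_0=\epsilon\phi$, where $\phi\in C_c^\infty(\R^2)$, $(\phi,\nabla V)\ne0$ and $\epsilon>0$ is small.
Then $a_*\ne0$, so the algebraic decay of the symmetric case fails even for small, compactly supported perturbations.
If $w_0=-(\log(e+|x|))^{-\mu}\partial_1V$ with $1/2<\mu<1$, then \eqref{law} shows that $|a(t)|$ is of exact order $(\log t)^{-\mu}$.
Since $\|u(t)-V\|_\infty\ge f(|a(t)|)$, the exponent $1/2$ in Corollary~\ref{C1} cannot be improved.
\vspace{3pt}\newline
{\rm (iii)} We do not treat higher degrees, nor data of finite renormalized energy outside $V+H^1$.
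\end{remark}

Our approach adapts an idea of Ishige and Tateishi~\cite{IT},
who studied Schr\"odinger heat semigroups with inverse square potentials in $\R^N$.
They divide each angular component of a solution by the corresponding harmonic function.
Inside the parabolic cone $|x|\lesssim\sqrt t$ the quotient is constant in space,
up to a remainder controlled by the time derivative.
The decay rate is then read from norms of the harmonic function on $B_{\sqrt t}$.

We carry this out for the nonlinear system~(P).
We center the solution at its zero, divide by $V$, and write $u(x+a(t),t)=V(x)e^{\zeta(x,t)}$.
The function $Y:=V\zeta-a\cdot\nabla V$ belongs to $L^2$ and solves the linearized equation
with a source that is quadratic in $\nabla\zeta$, $\RE\zeta$ and $\dot a$.
Inside the cone, $Y$ is close to the zero mode $-a\cdot\nabla V$,
and the logarithm in \eqref{law} is the squared $L^2(B_{\sqrt t})$ norm of $\partial_jV$.
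This zero mode decays like $|x|^{-N/2}$ with $N=2$, the borderline rate excluded in \cite{IT}.
The comparison principle used in \cite{IT} is not available for our system.
We replace it by a differential inequality for $\|Y\|_2$ (Proposition~\ref{P41}~(c)), which needs no smallness of the energy.
Division by $V$ and the resulting splitting of the energy go back to Mironescu~\cite{Mi}.
Lemma~\ref{L31} localizes a scaling argument of del Pino and Felmer~\cite{DF},
and Lemma~\ref{L42} is a variant of the coercivity estimates in \cite{GPS}.

Section~2 collects known facts on $V$ and on problem~(P).
In Section~3 we show that only one zero survives.
Section~4 contains the estimates of $\zeta$ and $Y$,
and Section~5 the proofs of the theorems and the corollary.

\section{Preliminaries}

This section records the published results that we use and some basic properties of the flow.
In Sections~2--4 the letters $c$ and $C$ stand for positive absolute constants unless we say otherwise.
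We fix a smooth radial function $0\le\chi\le1$ with $\chi=1$ in $B_1$ and $\chi=0$ outside $B_2$,
and put $\chi_R:=\chi(\cdot/R)$.

\subsection{The vortex and the linearized operator}

By \cite{CEQ,HH}, $V$ is smooth, $f'>0$ in $[0,\infty)$, and $1-f=O(r^{-2})$, $f'=O(r^{-3})$ as $r\to\infty$.
Hence $f$ is comparable to $\min\{r,1\}$, the differential of $V$ at $0$ is invertible, and
\begin{equation}\label{Vb}
|\nabla V|\le C\frac fr\le\frac{C}{1+r},\qquad |\nabla^2V|\le\frac{C}{(1+r)^2},
\qquad e(V)=\frac1{2r^2}+O(r^{-4}).
\end{equation}
Integration by parts in \eqref{en} gives, for $w\in H^1$,
\begin{equation}\label{enw}
\cE(V+w)=\int_{\R^2}\Big[\frac12|\nabla w|^2-\frac12(1-f^2)|w|^2+\frac14\big(2\RE(\bar Vw)+|w|^2\big)^2\Big]dx.
\end{equation}
The linearized operator and its quadratic form are
\begin{align*}
L\phi&:=-\Delta\phi-(1-f^2)\phi+2\RE(\bar V\phi)V,\\
\mathcal B(\phi)&:=\int_{\R^2}\big[|\nabla\phi|^2-(1-f^2)|\phi|^2+2(\RE(\bar V\phi))^2\big]dx.
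\end{align*}
Note that $L\partial_jV=0$.
We rely on the following known results.
Part~(a) is the local minimality of $V$ (\cite{Mi}; see also \cite{DFK,GPS}),
part~(b) is due to \cite{BMR} and \cite{Mi}, and part~(c) to \cite{DFK}.

\begin{proposition}\label{known}
\begin{itemize}
\item[{\rm (a)}] $\cE(V+w)\ge0$ for all $w\in H^1$.
\item[{\rm (b)}] Let $W$ be a smooth solution to $\Delta W+(1-|W|^2)W=0$ in $\R^2$ with $1-|W|^2\in L^2$.
Then $|W|\to1$ at infinity and $\int(1-|W|^2)^2dx=2\pi d^2$, where $d$ is the degree of $W$ on large circles.
If $d=1$, then $W=e^{i\vartheta}V(\cdot-x_0)$ for some $\vartheta\in\R$ and $x_0\in\R^2$.
\item[{\rm (c)}] Let $\phi\in H^1_{\rm loc}$ satisfy $\int[|\nabla\phi|^2+(1-f^2)|\phi|^2+(\RE(\bar V\phi))^2]dx<\infty$.
Then $\mathcal B(\phi)\ge0$, and equality holds only if $\phi=\alpha\cdot\nabla V$ for some $\alpha\in\R^2$.
\end{itemize}
\end{proposition}

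The operator $L$ is self-adjoint in the real Hilbert space $L^2(\R^2;{\bf C})$, with domain $H^2$.
By~(c) it is nonnegative, and it is injective because $\alpha\cdot\nabla V\notin L^2$ for $\alpha\neq0$.
The spectral theorem and the inequality $\|g\|_\infty^2\le C\|g\|_2\|g\|_{H^2}$ therefore give
\begin{equation}\label{sg}
\lim_{t\to\infty}\|e^{-tL}\phi\|_2=0,\qquad
\|e^{-tL}\phi\|_2+\|e^{-tL}\phi\|_\infty\le C(1+t^{-\frac12})\|\phi\|_2
\end{equation}
for $\phi\in L^2$ and $t>0$.

For a function $\xi$ on $\R^2\setminus\{0\}$, let $\xi^\perp$ be $\xi$ minus its mean over the circle of radius $|x|$.
Hardy's inequality and Wirtinger's inequality give
\begin{equation}\label{hardy}
\|\xi\|_{L^2(B_2)}\le C\|f\nabla\xi\|_{L^2(B_2)}+C\|\xi\|_{L^2(B_2\setminus B_1)},
\qquad
\|r^{-1}f\xi^\perp\|_2\le\|f\nabla\xi\|_2.
\end{equation}

\subsection{Solutions to problem (P)}

The function $w:=u-V$ solves
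\begin{equation}\label{weq}
\partial_tw+Lw=N(w):=-|w|^2V-\big(2\RE(\bar Vw)+|w|^2\big)w.
\end{equation}
We set
$$
E(t):=\cE(u(t)),\qquad D(t):=\|\partial_tu(t)\|_2+\|\partial_tu(t)\|_\infty.
$$

\begin{lemma}\label{L21}
Equation \eqref{weq} with $w(0)=w_0$ has a unique solution $w\in C([0,\infty);H^1)$,
and $w\in C^1((0,\infty);H^k)$ for all $k$. The function $E$ is nonincreasing and
\begin{equation}\label{wb}
\|w(t)\|_2\le\|w_0\|_2+\sqrt{tE(0)},\qquad\|\nabla w(t)\|_2^2\le2E(t)+\|w(t)\|_2^2.
\end{equation}
Moreover, $|u|\le2$ for $t\ge1/2$, and
\begin{equation}\label{Db}
\|u(t)\|_{C^3(\R^2)}\le C,\qquad D(t)^2\le C\big(E(t-\tfrac12)-E(t)\big)\quad\mbox{for}\quad t\ge1.
\end{equation}
\end{lemma}
{\bf Proof.}
The map $N:H^1\to L^2$ is Lipschitz on bounded sets, so local well-posedness and smoothing are standard.
We have $E'=-\|\partial_tu\|_2^2$. Together with $E\ge0$ and \eqref{enw}, this gives \eqref{wb} and global existence.
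Since $(\partial_t-\Delta)|u|^2\le2(1-|u|^2)|u|^2$, comparison yields $|u|^2\le(1-e^{-2t})^{-1}$.
The $C^3$ bound follows by parabolic regularity.
Finally, $g:=\partial_tu$ satisfies $|\partial_tg-\Delta g|\le C|g|$ for $t\ge1/2$.
Hence $D(t)\le C\|g(s)\|_2$ for $s\in[t-\frac12,t-\frac14]$, and we square this and integrate in $s$.
$\Box$\vspace{5pt}

From \eqref{Db} we obtain
\begin{equation}\label{Dint}
\lim_{t\to\infty}D(t)=0,\qquad\int_1^\infty D^2\,dt\le CE(0),\qquad
\int_1^\infty tD^2\,dt\le C\int_{1/2}^\infty E\,dt.
\end{equation}

\section{Disappearance of additional zeros}

We show here that a solution with small time derivative looks like a single vortex.

\begin{proposition}\label{P31}
For any $E_0>0$ and $\epsilon>0$ there is $\delta>0$ with the following property.
Let $u$ be a solution to problem~{\rm (P)}, and let $t\ge1$ satisfy $E(t)\le E_0$ and $D(t)\le\delta$.
Then there are $a\in\R^2$ and $\vartheta\in\R$ such that $u(a,t)=0$ and
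\begin{equation}\label{close}
\big\|e^{-i\vartheta}u(a+\cdot,t)-V\big\|_{C^1(B_2)}+\big\||u(a+\cdot,t)|-f\big\|_\infty\le\epsilon.
\end{equation}
\end{proposition}

The proof rests on the next lemma, by which two discs together cannot hold much more energy than one vortex.

\begin{lemma}\label{L31}
Let $u\in V+H^1$ with $|u|\le2$, let $x_1,x_2\in\R^2$ and $\lambda\ge2$. Then
$$
\frac12\int_{B(x_1,\lambda)\cup B(x_2,\lambda)}|\nabla u|^2\,dx+\frac18\int_{\R^2}(1-|u|^2)^2\,dx
\le\cE(u)+\pi\log\lambda+C.
$$
\end{lemma}
{\bf Proof.}
Put $\eta(x):=(1-\chi_\lambda(x-x_1))(1-\chi_\lambda(x-x_2))$ and $\tilde u(x):=(\eta u)(\lambda x)$.
Since $V(\lambda\,\cdot)-V\in H^1$, we have $\tilde u\in V+H^1$.
Also $\|\Delta\eta\|_1\le C$, and the set $\{\eta\ne1\}$ has area at most $8\pi\lambda^2$. For large $R$ it follows that
\begin{align*}
\int_{B_R}e(\tilde u)\,dx
&=\int_{B_{\lambda R}}\Big[\frac12\eta^2|\nabla u|^2-\frac12|u|^2\eta\Delta\eta+\frac1{4\lambda^2}(1-\eta^2|u|^2)^2\Big]dx\\
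&\le\int_{B_{\lambda R}}\Big[e(u)-\frac12(1-\eta^2)|\nabla u|^2-\frac18(1-|u|^2)^2\Big]dx+C.
\end{align*}
Subtract $\int_{B_R}e(V)\,dx$ and let $R\to\infty$.
By \eqref{Vb}, $\int_{B_{\lambda R}\setminus B_R}e(V)\,dx\to\pi\log\lambda$.
The lemma now follows from $\cE(\tilde u)\ge0$.
$\Box$\vspace{5pt}

\noindent{\bf Proof of Proposition~\ref{P31}.}
Suppose that the assertion fails along a sequence $u_k$ of time slices of solutions.
Then $\cE(u_k)\le E_0$, $\|u_k\|_{C^3}\le C$, and $\Delta u_k+(1-|u_k|^2)u_k\to0$ uniformly.
Since $u_k-V\to0$ at infinity, $u_k$ has degree one on large circles. Thus it has a zero $a_k$.

For any points $x_k$, a subsequence of $u_k(x_k+\cdot)$ converges in $C^2_{\rm loc}$ to a stationary solution $W$,
and $1-|W|^2\in L^2$ by Lemma~\ref{L31}.
Let $d$ be the degree of $W$. By Proposition~\ref{known}~(b), $|W|\equiv1$ if $d=0$.
Since $|W|\to1$ at infinity, the Cauchy--Schwarz inequality on circles gives
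\begin{equation}\label{low}
\liminf_{\lambda\to\infty}\frac1{2\log\lambda}\int_{B_\lambda}|\nabla W|^2\,dx\ge\pi d^2.
\end{equation}

Let $W_0$ be such a limit for $x_k=a_k$, and pass to the corresponding subsequence.
Since $W_0(0)=0$, its degree $d_0$ is not zero.
Let $W$ be a limit for points with $|x_k-a_k|\to\infty$.
Apply Lemma~\ref{L31} with the centers $a_k$ and $x_k$, and let first $k\to\infty$ and then $\lambda\to\infty$.
By \eqref{low}, $d_0^2+d^2\le1$. Hence $d=0$ and $|u_k(x_k)|\to1$.
As the points $x_k$ are arbitrary, $|u_k(a_k+\cdot)|\to|W_0|$ uniformly in $\R^2$.

In particular, there is $\lambda_0$ such that $u_k$ has no zero outside $B(a_k,\lambda_0)$ for large $k$. Therefore $d_0=1$.
By Proposition~\ref{known}~(b) and $W_0(0)=0$ we get $W_0=e^{i\vartheta}V$.
Thus \eqref{close} holds for large $k$, which is a contradiction.
$\Box$

\section{The quotient by the vortex}

In this section we estimate the quotient of the solution by the vortex centered at its zero.
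Let $\epsilon_0>0$ be a small absolute constant, to be fixed below; the constants $c$ and $C$ do not depend on it.
We call $T\ge1$ {\it admissible} if, for all $t\ge T$, we have $D(t)\le\epsilon_0$
and the conclusion of Proposition~\ref{P31} holds with $\epsilon=\epsilon_0$.
By \eqref{Dint} every solution has an admissible time.
By \eqref{enw} and \eqref{Db}, $T=1$ is admissible if $\|w_0\|_{H^1}$ is small enough.

Let $T$ be admissible and $t\ge T$.
The first function in \eqref{close} vanishes at the origin, so it is bounded by $C\epsilon_0f$ in $B_2$.
Hence $a=a(t)$ is the only zero of $u(t)$, and it is nondegenerate.
By the implicit function theorem, $a(t)$ is smooth and
\begin{equation}\label{adot}
|\dot a|\le CD.
\end{equation}
Set $U(x,t):=u(x+a(t),t)$ and $G(x,t):=(\partial_tu)(x+a(t),t)$, so that $G=\Delta U+(1-|U|^2)U$.
The quotient $U/V$ does not vanish in $\R^2\setminus\{0\}$, is close to $e^{i\vartheta}$ in $B_2$, and tends to $1$ at infinity.
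Thus there is a unique smooth function $\zeta=\sigma+i\varphi$ on $(\R^2\setminus\{0\})\times[T,\infty)$, tending to $0$ as $|x|\to\infty$, such that
\begin{equation}\label{sig}
U=Ve^{\zeta},\qquad\|\sigma\|_\infty\le C\epsilon_0\le\frac12.
\end{equation}
At each time $\zeta$ and $f\nabla\zeta$ are bounded. We do not assume that $\varphi$ is small. Define
$$
Y:=V\zeta-a\cdot\nabla V,\qquad y:=\|Y\|_2,\qquad
n=n(\zeta):=\big(\|f\nabla\zeta\|_2^2+\|\sigma\|_2^2\big)^{\frac12}.
$$
We have the identities
\begin{align}
w(a+\cdot)&=Y+V(e^\zeta-1-\zeta)-\big(V(a+\cdot)-V-a\cdot\nabla V\big),\label{wY}\\
\RE(\bar VY)&=f^2\sigma-f\,a\cdot\nabla f.\label{reY}
\end{align}
For large $|x|$ we have $\zeta=\log(1+(U-V)/V)$, where $U-V\in L^4$ and $\nabla(U-V)\in L^2$.
So \eqref{Vb}, \eqref{wY} and \eqref{reY} show that $y$ and $n$ are finite and locally bounded in $t$.

\begin{proposition}\label{P41}
If $\epsilon_0$ is small enough, then the following assertions hold for $t\ge T$.
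\begin{itemize}
\item[{\rm (a)}] $|a|\le C(y+n)$ and $\|f\nabla\zeta\|_\infty\le C(n+D)$.
\item[{\rm (b)}] $E\le Cn^2$ and $n^2\le C(E+D^2)$.
\item[{\rm (c)}] $Y$ is locally Lipschitz in $t$ with values in $L^2$, and for almost all $t$
$$
\frac{d}{dt}y^2+cn^2\le CD^2(1+y^2).
$$
\item[{\rm (d)}] $\partial_tY+LY=F_1+F_2$ in the sense of distributions in $\R^2$, where
$$
\|F_1\|_1\le C(n^2+D^2),\qquad F_2=V\,\dot a\cdot\nabla\zeta,\qquad\|F_2\|_2\le CDn.
$$
\end{itemize}
\end{proposition}

\subsection{Coercivity}

We begin with a pointwise bound.

\begin{lemma}\label{L41}
For $t\ge T$ we have $\|f\nabla\zeta\|_\infty\le C(n+D)$.
\end{lemma}
{\bf Proof.}
For $\vartheta\in\R$ put $z:=e^{-i\vartheta}U-V=V(e^{\zeta-i\vartheta}-1)$. Then
\begin{equation}\label{z}
|z|\le C|\zeta-i\vartheta|,\qquad|\Delta z|\le D+C|z|,\qquad
f|\nabla\zeta|\le C\big(|\nabla z|+r^{-1}|z|\big).
\end{equation}
Let $\vartheta$ be the mean of $\varphi$ over $B_2\setminus B_1$.
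By \eqref{hardy} and Poincar\'e's inequality, $\|z\|_{L^2(B_2)}\le Cn$.
Interior elliptic estimates give $\|z\|_{C^1(B_1)}\le C(n+D)$.
Since $z(0)=0$, the last inequality in \eqref{z} proves the bound in $B_1$.
For $|x_0|\ge1$, let $\vartheta$ be the mean of $\varphi$ over $B(x_0,1/2)$.
The same argument gives $|z(x_0)|+|\nabla z(x_0)|\le C(n+D)$, and hence the bound at $x_0$.
$\Box$\vspace{5pt}

For $\zeta=\sigma+i\varphi$ define $Q(\zeta):=Q_0(\zeta)+I(\zeta)$, where
$$
Q_0(\zeta):=\int_{\R^2}\big(f^2|\nabla\zeta|^2+2f^4\sigma^2\big)dx,\qquad
I(\zeta):=4\int_{\R^2}\frac{f^2}{r^2}\,\sigma\,\partial_\theta\varphi\,dx.
$$
By \eqref{hardy} and the boundedness of $f/r$,
\begin{equation}\label{Q0}
cn(\zeta)^2\le Q_0(\zeta)\le Cn(\zeta)^2,\qquad|I(\zeta)|\le Cn(\zeta)^2.
\end{equation}

\begin{lemma}\label{L42}
For every $K>0$ there is $c_K>0$ such that $Q(\zeta)\ge c_K$ for all locally Lipschitz functions $\zeta$ on $\R^2\setminus\{0\}$
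with $n(\zeta)=1$ and $\|f\nabla\zeta\|_\infty\le K$.
\end{lemma}
{\bf Proof.}
Suppose that $Q(\zeta_k)\le1/k$ for a sequence of such functions.
After adding imaginary constants and passing to a subsequence,
$\zeta_k\to\zeta$ locally uniformly and weakly in $H^1_{\rm loc}(\R^2\setminus\{0\})$.
The region $\{r>R\}$ contributes at most $C/R$ to $I(\zeta_k)$, and $B_\rho$ contributes at most $CK\rho$.
Hence $I(\zeta_k)\to I(\zeta)$. It follows that $Q(\zeta)\le0$ and, by \eqref{Q0}, that $I(\zeta)<0$.

Put $\xi:=\zeta^\perp$. Since $I(\xi)=I(\zeta)$ and $Q_0(\xi)\le Q_0(\zeta)$, we have $\xi\ne0$ and $Q(\xi)\le0$.
The gradient bound gives $|\xi|\le CK$ in $B_1$.
By \eqref{Vb} and \eqref{hardy}, Proposition~\ref{known}~(c) applies to $V\xi$. We have
$$
|\nabla(V\xi)|^2=f^2|\nabla\xi|^2+|\nabla V|^2|\xi|^2+f\nabla f\cdot\nabla|\xi|^2+2\frac{f^2}{r^2}\IM(\bar\xi\,\partial_\theta\xi),
$$
and \eqref{ode} is equivalent to
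\begin{equation}\label{divf}
\dv(f\nabla f)=|\nabla V|^2-(1-f^2)f^2.
\end{equation}
Integration by parts therefore gives $\mathcal B(V\xi)=Q(\xi)\le0$.
There are no boundary terms, because $\xi$ is bounded near $0$, $r^{-1}f\xi\in L^2$ and $f'=O(r^{-3})$.
Thus $V\xi=\alpha\cdot\nabla V$ with $\alpha\neq0$.
This is impossible, since $V\xi\to0$ at the origin while $\alpha\cdot\nabla V(0)\ne0$.
$\Box$\vspace{5pt}

Let us return to the solution.
If $0<n$ and $D\le n$, then Lemmas~\ref{L41} and~\ref{L42} apply to $\zeta/n$.
If $n\le D$, we use \eqref{Q0}. In all cases
\begin{equation}\label{coer}
Q(\zeta)\ge cn^2-CD^2\quad\mbox{for}\quad t\ge T.
\end{equation}

\subsection{Energy identities}

{\bf Proof of Proposition~\ref{P41}.}
Assertion~(a) follows from \eqref{reY} and Lemma~\ref{L41}.
For the other assertions we write $\beta:=e^{2\sigma}-1$.
\vspace{3pt}\newline
\underline{Step 1}: We prove (b).
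The integral of $e(u)$ over the symmetric difference of $B_R$ and $B(a,R)$ tends to $0$ as $R\to\infty$.
Hence $E=\lim_{R\to\infty}\int_{B_R}(e(U)-e(V))\,dx$. By \eqref{divf},
$$
e(U)-e(V)=\frac12f^2e^{2\sigma}|\nabla\zeta|^2+\frac14f^4\beta^2+\frac{f^2}{r^2}(1+\beta)\partial_\theta\varphi+\frac12\dv(\beta f\nabla f).
$$
The divergence term does not contribute in the limit, and $\partial_\theta\varphi$ has mean zero on circles.
By \eqref{sig} we obtain $|E-\frac12Q(\zeta)|\le C\epsilon_0n^2$.
For small $\epsilon_0$, assertion~(b) follows from \eqref{Q0} and \eqref{coer}.
\vspace{3pt}\newline
\underline{Step 2}: We prove (c).
We have $U\partial_t\zeta=G+\dot a\cdot\nabla U$ and $\nabla U=e^\zeta\nabla V+U\nabla\zeta$. Therefore
\begin{equation}\label{Yt}
\partial_tY=e^{-\zeta}G+F_2,\qquad F_2=V\,\dot a\cdot\nabla\zeta.
\end{equation}
By \eqref{adot}, $\|F_2\|_2\le CDn$. In particular $\partial_tY$ is locally bounded in $L^2$.
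Since $e^{-\zeta}=e^{-2\sigma}e^{\bar\zeta}$,
$$
\big|(e^{-\zeta}G,Y)-(G,e^\zeta Y)\big|\le C\|G\|_\infty\|\sigma\|_2\|Y\|_2\le CDny.
$$
Thus
\begin{equation}\label{y1}
\frac12\frac{d}{dt}y^2\le(G,e^\zeta Y)+CDny,\qquad
e^\zeta Y=U\zeta-a\cdot\nabla U+U\,a\cdot\nabla\zeta.
\end{equation}
We pair each of the three terms of $e^\zeta Y$ with $\chi_RG$ and let $R\to\infty$.

The third term contributes at most $C|a|Dn\le CDn(y+n)$.
The second term contributes nothing. Indeed,
$$
\RE(G\,\partial_j\bar U)=\sum_k\partial_k\RE(\partial_kU\,\partial_j\bar U)-\partial_je(U),
$$
so that $|(\chi_RG,\partial_jU)|\le CR^{-1}\int_{B_{2R}\setminus B_R}e(U)\,dx\to0$.

For the first term we use $\RE(G\,\overline{U\zeta})=\sigma\RE(\bar UG)+\varphi\IM(\bar UG)$. By \eqref{ode},
\begin{align*}
\RE(\bar UG)&=e^\sigma\dv(f^2\nabla e^\sigma)-f^2e^{2\sigma}\Big(|\nabla\varphi|^2+\frac2{r^2}\partial_\theta\varphi\Big)-f^4e^{2\sigma}\beta,\\
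\IM(\bar UG)&=\dv(f^2e^{2\sigma}\nabla\varphi)+\frac{f^2}{r^2}\partial_\theta\beta.
\end{align*}
We integrate by parts. The boundary terms on $\partial B_\rho$ are $O(\rho^2)$ as $\rho\to0$.
The terms containing $\nabla\chi_R$ are bounded by $C\|\zeta\|_\infty\|\nabla\zeta\|_{L^2(B_{2R}\setminus B_R)}$, which tends to $0$. Hence
$$
-\lim_{R\to\infty}(\chi_RG,U\zeta)
=\int_{\R^2}\Big[f^2e^{2\sigma}(1+\sigma)|\nabla\zeta|^2+f^4e^{2\sigma}\beta\sigma
+\frac{f^2}{r^2}(2\sigma e^{2\sigma}+\beta)\partial_\theta\varphi\Big]dx.
$$
By \eqref{sig} the right-hand side differs from $Q(\zeta)$ by at most $C\epsilon_0n^2$.
Now \eqref{coer}, \eqref{y1} and $D\le\epsilon_0$ give
$$
\frac12\frac{d}{dt}y^2\le-cn^2+C\epsilon_0n^2+CD^2+CDny.
$$
We fix $\epsilon_0$ small, and (c) follows from Young's inequality.
\vspace{3pt}\newline
\underline{Step 3}: We prove (d). In $\R^2\setminus\{0\}$, the equation for $V$ gives
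\begin{align*}
e^{-\zeta}G&=V\Delta\zeta+2\nabla V\cdot\nabla\zeta+V\sum_j(\partial_j\zeta)^2-f^2\beta V,\\
-L(V\zeta)&=V\Delta\zeta+2\nabla V\cdot\nabla\zeta-2f^2\sigma V.
\end{align*}
Since $L\partial_jV=0$, identity \eqref{Yt} becomes $\partial_tY+LY=F_1+F_2$ with
$$
F_1:=V\Big(\sum_j(\partial_j\zeta)^2-f^2(\beta-2\sigma)\Big).
$$
Outside $B_1$ we have $|F_1|\le C(f^2|\nabla\zeta|^2+\sigma^2)$.
In $B_1$, Lemma~\ref{L41} gives $|F_1|\le C(n+D)^2r^{-1}+C\sigma^2$. This proves the bound on $\|F_1\|_1$.
The function $V\zeta$ is Lipschitz near the origin, so the equation holds across $x=0$.
$\Box$

\section{Proofs of Theorems~\ref{T1} and \ref{T2}}

We now combine Proposition~\ref{P41} with the properties of $L$.
Throughout this section $T$ is an admissible time and $F:=F_1+F_2$.
\vspace{5pt}

\noindent{\bf Proof of Theorem~\ref{T1}.}\newline
\underline{Step 1}: Decay of the energy.
By Proposition~\ref{P41}~(c), \eqref{Dint} and Gronwall's lemma,
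\begin{equation}\label{gron}
y(t)^2+c\int_T^tn^2\,ds\le(1+y(T)^2)e^{CE(0)}-1\quad\mbox{for}\quad t\ge T.
\end{equation}
By Proposition~\ref{P41}~(b), $E$ is integrable on $(0,\infty)$.
As $E$ is nonincreasing, $E(t)=o(t^{-1})$. Using \eqref{Db} and \eqref{Dint} we obtain
\begin{equation}\label{dec}
n(t)+D(t)=o(t^{-\frac12}),\qquad\int_T^\infty(n^2+tD^2)\,dt<\infty.
\end{equation}
\underline{Step 2}: Decay of $Y$.
Let $T\le s<t$ and $\phi\in H^2$. Testing the equation in Proposition~\ref{P41}~(d) with $e^{-(t-\tau)L}\phi$ gives
$$
(Y(t),\phi)=(e^{-(t-s)L}Y(s),\phi)+\int_s^t(F(\tau),e^{-(t-\tau)L}\phi)\,d\tau.
$$
By \eqref{sg},
$$
y(t)\le\|e^{-(t-s)L}Y(s)\|_2+C\int_s^t\big(1+(t-\tau)^{-\frac12}\big)(n^2+D^2)\,d\tau.
$$
By \eqref{sg} and \eqref{dec}, $\limsup_{t\to\infty}y(t)\le C\int_s^\infty(n^2+D^2)\,d\tau$ for every $s\ge T$.
Hence, by Proposition~\ref{P41}~(a),
\begin{equation}\label{y0}
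y(t)\to0,\qquad a(t)\to0\quad\mbox{as}\quad t\to\infty.
\end{equation}
\underline{Step 3}: Assertion (a).
We have $Y/V=\zeta-a\cdot\nabla V/V$.
Thus the $H^1(\R^2\setminus B_1)$ norm of $Y/V$ is at most $C(y+n)$, and
\begin{equation}\label{L4}
\|\zeta\|_{L^4(\R^2\setminus B_1)}\le C(y+n).
\end{equation}
By \eqref{sig}, $|e^\zeta-1-\zeta|\le C\min\{|\zeta|,|\zeta|^2\}$.
We use the first bound in $B_1$, where $V\zeta=Y+a\cdot\nabla V$, and the second one outside $B_1$.
The last term in \eqref{wY} has $L^2$ norm at most $C|a|^2$. Therefore
\begin{equation}\label{w2}
\|w\|_2\le C(y+n)+C(y+n)^2.
\end{equation}
So $\|w(t)\|_2\to0$. By \eqref{wb} we get $\|w(t)\|_{H^1}\to0$, and the gradient bound in \eqref{Db} gives $\|w(t)\|_\infty\to0$.
\vspace{3pt}\newline
\underline{Step 4}: Assertion (b).
The uniqueness of the zero was shown in Section~4.
Put $e_1:=(1,0)$ and $\tilde\zeta:=\chi_{1/2}\zeta(e_1)+(1-\chi_{1/2})\zeta$.
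By Lemma~\ref{L41} and \eqref{L4},
$$
\|\nabla\tilde\zeta\|_2+\|\nabla\tilde\zeta\|_\infty\le C(n+D),\qquad\|\tilde\zeta\|_4\le C(y+n+D).
$$
For $4<p<\infty$, the Gagliardo--Nirenberg inequality, \eqref{dec} and \eqref{y0} give
$$
\|\tilde\zeta\|_\infty\le C_p\big(\|\tilde\zeta\|_p+\|\nabla\tilde\zeta\|_\infty\big)
\le C_p\big(\|\tilde\zeta\|_4^{\frac4p}\|\nabla\tilde\zeta\|_2^{1-\frac4p}+\|\nabla\tilde\zeta\|_\infty\big)
=O(t^{-\frac12+\frac2p}).
$$
In $B_1$, Lemma~\ref{L41} gives $|\zeta-\zeta(e_1)|\le C(n+D)(1+|\log r|)$. Hence
$$
\|U-V\|_\infty\le C\|f\zeta\|_\infty\le C\big(\|\tilde\zeta\|_\infty+n+D\big),
$$
and (b) follows.
\vspace{3pt}\newline
\underline{Step 5}: Assertion (c).
Let $\kappa:=\|w_0\|_{H^1}$ be small. Then $E(0)\le C\kappa^2$ and $T=1$ is admissible.
By \eqref{wb}, $\|w(t)\|_{H^1}\le C\kappa$ for $t\le1$.
Since $|\partial_tw-\Delta w|\le C|w|$ for $t\ge1/2$, we also have $\|w(1)\|_{C^1}\le C\kappa$.

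At time $t=1$ we get $f(|a|)=|w(a)|\le C\kappa$, so that $|a|\le C\kappa$.
The function $q:=U-V$ then satisfies $q(0)=0$ and $\|q\|_{C^1}+\|q\|_4\le C\kappa$.
Hence $|q|\le C\kappa f$ and $\zeta=\log(1+q/V)$. This gives
\begin{equation}\label{t1}
\|\zeta(1)\|_\infty+\|\zeta(1)\|_4\le C\kappa,
\end{equation}
and $y(1)\le C\kappa$ by \eqref{wY}.
From \eqref{gron}, Proposition~\ref{P41}, \eqref{Db} and \eqref{Dint} we conclude that
\begin{equation}\label{small}
\sup_{t\ge1}\,(y+n+|a|)^2+\int_1^\infty(n^2+tD^2)\,dt\le C\kappa^2.
\end{equation}
Assertion~(c) follows from \eqref{w2} and \eqref{wb}.
$\Box$\vspace{5pt}

\noindent{\bf Proof of Theorem~\ref{T2}.}
Fix $j\in\{1,2\}$ and put $\Phi_R:=\chi_R\partial_jV$ for $R\ge1$. By \eqref{Vb} and $L\partial_jV=0$,
\begin{equation}\label{Phi}
\|\Phi_R\|_\infty+\|\nabla\Phi_R\|_2\le C,\qquad\|\Phi_R\|_2^2\le C\log(1+R),\qquad\|L\Phi_R\|_2\le CR^{-2}.
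\end{equation}
Given a large time $t$, we take $R=\sqrt t$ and compute $(Y(t),\Phi_R)$ in two ways.
\vspace{3pt}\newline
\underline{Step 1}: The profile inside the parabolic cone.
By rotational symmetry and \eqref{Vb},
$$
(\partial_kV,\Phi_R)=\frac{\delta_{jk}}2\int_{\R^2}\chi_R|\nabla V|^2\,dx=\delta_{jk}\Big(\frac\pi2\log t+O(1)\Big).
$$
Since $\partial_j\theta$ has mean zero on circles, \eqref{hardy} and \eqref{dec} give
$$
|(V\zeta,\Phi_R)|=\Big|\int_{\R^2}\chi_R\big(\sigma f\partial_jf+f^2\varphi^\perp\partial_j\theta\big)dx\Big|\le CRn(t)=o(1).
$$
As $a(t)\to0$, we obtain
\begin{equation}\label{way1}
(Y(t),\Phi_{\sqrt t})=-\frac\pi2a_j(t)\log t+o(1).
\end{equation}
\underline{Step 2}: The evolution with $R$ fixed.
Test \eqref{weq} on $(0,T)$, and the equation for $Y$ on $(T,t)$, with $\Phi_R$.
By \eqref{Phi} and \eqref{y0}, the terms containing $L\Phi_R$ are bounded by
$$
\frac Ct\Big(\int_0^T\|w\|_2\,ds+\int_T^ty\,ds\Big)=o(1).
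$$
Also $\|\nabla V\|_{L^2(B_{2R}\setminus B_R)}\le C$ and $w_0\in L^2$, so the part of $(w_0,\Phi_R)$ outside $B_R$ tends to $0$. Hence
\begin{equation}\label{way2}
(Y(t),\Phi_R)=\int_{B_{\sqrt t}}\RE(\overline{w_0}\,\partial_jV)\,dx+J_1+J_2+J_3+o(1),
\end{equation}
where
$$
J_1:=\int_0^T(N(w),\Phi_R)\,ds,\qquad J_2:=(Y(T)-w(T),\Phi_R),\qquad J_3:=\int_T^t(F,\Phi_R)\,ds.
$$
\underline{Step 3}: Convergence of $J_1$, $J_2$ and $J_3$ as $t\to\infty$.
The term $J_1$ converges because $\|N(w)\|_1\le C(\|w\|_2^2+\|w\|_3^3)$ is bounded on $(0,T)$.

By \eqref{wY}, with all functions taken at time $T$,
$$
J_2=(w,\Phi_R(\cdot-a)-\Phi_R)+\big(V(a+\cdot)-V-a\cdot\nabla V,\Phi_R\big)-\big(V(e^\zeta-1-\zeta),\Phi_R\big).
$$
The first term converges because $\nabla\Phi_R\to\nabla\partial_jV$ in $L^2$.
The other two converge by dominated convergence. Here we use \eqref{Vb}, the boundedness of $\zeta(T)$, and
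\begin{equation}\label{zout}
|\zeta|\le C\big(|Y|+|a|r^{-1}\big)\quad\mbox{for}\quad r\ge1.
\end{equation}

Consider $J_3$ at a time $s\ge T$.
The pairing $(F_1,\Phi_R)$ converges as $R\to\infty$ and is bounded by $C(n^2+D^2)$.
For $R'\ge R\ge1$, the function $V(\overline{\Phi_{R'}}-\overline{\Phi_R})$ vanishes in $B_R$ and its gradient is bounded by $Cr^{-2}$.
Integrating by parts and using \eqref{adot} and \eqref{zout}, we find
\begin{equation}\label{tail}
|(F_2,\Phi_{R'}-\Phi_R)|\le CD\,(y+|a|)R^{-1}.
\end{equation}
Thus $(F_2,\Phi_R)$ also converges.
We use \eqref{Phi} for radii up to $s$ and \eqref{tail} for larger radii. This gives, uniformly in $R\ge1$,
$$
|(F_2,\Phi_R)|\le CDn\sqrt{\log(1+s)}+CD\,(y+|a|)s^{-1}.
$$
Consequently
\begin{equation}\label{maj}
|(F(s),\Phi_R)|\le C\big(n^2+sD^2+(y+|a|)^2s^{-2}\big).
\end{equation}
The right-hand side is integrable on $(T,\infty)$ by \eqref{dec} and \eqref{y0}.
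So $J_3$ converges by dominated convergence.

Now \eqref{way1} and \eqref{way2} give \eqref{law} with $b_j:=-\lim_{t\to\infty}(J_1+J_2+J_3)$.
If $\kappa=\|w_0\|_{H^1}\le\kappa_0$, we take $T=1$.
Then $|J_1|\le C\kappa^2$ by Theorem~\ref{T1}~(c).
We have $|J_2|\le C\kappa^2$ by \eqref{t1}, \eqref{small}, \eqref{Phi} and \eqref{zout},
and $|J_3|\le C\kappa^2$ by \eqref{small} and \eqref{maj}.
Hence $|b|\le C\kappa^2$.
$\Box$\vspace{5pt}

\noindent{\bf Proof of Corollary~\ref{C1}.}
By Theorem~\ref{T1}~(b) and \eqref{Vb},
$$
\|u(t)-V+a(t)\cdot\nabla V\|_\infty=O\big(|a(t)|^2+t^{-\frac14}\big).
$$
Since $w_0\in L^2$ and $\|\nabla V\|_{L^2(B_R)}^2=O(\log R)$, the integral in \eqref{law} is $o(\sqrt{\log t})$.
Hence $a(t)=o((\log t)^{-1/2})$, which proves the first assertion.
If $(1+|x|)^{-1}w_0\in L^1$, the integral converges to $(w_0,\nabla V)$. Then $a(t)\log t\to a_*$, which proves the second.
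$\Box$

\end{document}
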